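\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ev}{ev}
\def\bA{\mathbb{A}}
\def\bR{\mathbb{R}}
\def\bF{\mathbb{F}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}

\title{Minimal log discrepancies in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shokurov's conjecture that the minimal log discrepancy is at most the dimension for strongly $F$-regular singularities, for klt singularities with a log resolution, and for normal quasi-homogeneous singularities, in every dimension and every positive characteristic. In the first two cases we also show that every curve through the singular point which meets the smooth locus is covered by an axis of a formal plane mapping finitely to the singularity.
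\end{abstract}

\maketitle

\section{Introduction and main results}

Shokurov \cite{Sh} conjectured that the minimal log discrepancy of a singularity is at most its dimension; see also \cite{Am}. In characteristic zero this was known in special cases, among them local complete intersections \cite{EM} and isolated Fano cone singularities \cite{LZ}, before Landi \cite{La} proved it in general. His proof uses crepant resolutions by smooth Artin stacks, whose existence is a theorem in characteristic zero. In positive characteristic, jet schemes give the bound for local complete intersections \cite{IR}. To our knowledge, no bound depending only on the dimension was known even for strongly $F$-regular singularities. We prove the sharp bound for these and for klt singularities with a log resolution, with no restriction on the characteristic.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A \emph{pair} $(X,\Delta)$ consists of a normal variety $X$ over $k$ and an effective $\bR$-divisor $\Delta$ such that $K_X+\Delta$ is $\bR$-Cartier. We write $a(E;X,\Delta)$ for the log discrepancy of a prime divisor $E$ over $X$. For a closed point $x\in X$,
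$$
\mld_x(X,\Delta):=\inf\{a(E;X,\Delta)\mid E\text{ has center }x\}.
$$

We say that $X$ satisfies the \emph{Izumi condition} at $x$ if there is a pair $(X,\Delta_0)$, defined near $x$, with the following property: for each nonzero $g\in\cO_{X,x}$ there is a constant $c>0$ such that
\begin{equation}\label{eqI}
\ord_E g\le c\cdot a(E;X,\Delta_0)\quad\text{for all $E$ with center $x$.}
\end{equation}
By Lemma \ref{lemI} below, this holds in each of the following cases:
\begin{itemize}
\item[(i)] $\cO_{X,x}$ is strongly $F$-regular;
\item[(ii)] near $x$ there is a klt pair $(X,\Delta_0)$ which has a log resolution.
\end{itemize}
No resolution of singularities is assumed in (i), and no $F$-purity in (ii).

If $\Gamma\subset X$ is an integral curve not contained in $\Sing X$, then $\mult_\Gamma\Delta$ denotes the multiplicity of $\Delta$ at a general point of $\Gamma$.

\begin{theorem}\label{main}
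Let $(X,\Delta)$ be a pair of dimension $n\ge2$. Suppose that $X$ satisfies the Izumi condition at a closed point $x$, for instance that {\rm(i)} or {\rm(ii)} holds. Then
$$
\mld_x(X,\Delta)\le n-\mult_\Gamma\Delta
$$
for every integral curve $\Gamma\not\subset\Sing X$ through $x$. In particular $\mld_x(X,\Delta)\le n$. If equality holds, then $\Delta=0$ near $x$. If $\mld_x(X,\Delta)>n-1$, then $\lfloor\Delta\rfloor=0$ near $x$.
\end{theorem}

The proof goes through a local counterpart of the existence of rational curves on Fano varieties.

\begin{theorem}\label{plane}
Let $x$ be a singular closed point of a normal variety $X$ at which the Izumi condition holds. Let $\Gamma\not\subset\Sing X$ be an integral curve through $x$. Then there is a $k$-morphism
$$\psi:\Spec k[[u,t]]\to X$$
which sends the closed point to $x$, sends all other points to the smooth locus, and maps the axis $\{t=0\}$ dominantly to $\Gamma$. In particular, $k[[u,t]]$ is finite over $\widehat{\cO}_{X,x}$.
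\end{theorem}

For quasi-homogeneous singularities the bound needs no further hypothesis.

\begin{proposition}\label{cone}
Let $(X,\Delta)$ be a pair of dimension $n\ge 2$, where $X=\Spec\bigoplus_{i\ge0}R_i$ with $R_0=k$. If $x$ is the vertex, then $\mld_x(X,\Delta)\le n$.
\end{proposition}

\begin{example}
(a) Surfaces have log resolutions. So by Theorem \ref{plane}, the completion of any klt surface singularity has a finite cover by $\Spec k[[u,t]]$, also for $p=2,3,5$. For rational double points this is due to Artin \cite{Ar}.

(b) Theorem \ref{plane} fails for log canonical singularities. Let $X$ be the cone over a polarized abelian variety. A morphism from the punctured spectrum of $k[[u,t]]$ to the abelian variety extends over the closed point. Hence so does any lift to the $\mathbb G_m$-torsor $X\setminus\{x\}$, and the closed point cannot go to $x$.
\end{example}

\begin{remark}
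Theorem \ref{main} also gives $\mld_x(X,\Delta)\le n$ whenever $(X,\Delta)$ has a crepant birational model with effective boundary that satisfies the Izumi condition at some point above $x$. We do not prove the bound for arbitrary log canonical pairs in characteristic $p$. Nor do we treat Shokurov's further conjecture that $\mld_x(X,\Delta)>n-1$ forces $X$ to be smooth at $x$.
\end{remark}

The argument has two steps. First we consider curve germs through $x$ that deform into the smooth locus. Krull's principal ideal theorem bounds their codimension in the space of all such deformations, and this yields divisors whose log discrepancies are bounded in terms of the $\delta$-invariant of the germ. Second, we compose with powers of Frobenius. This preserves the $\delta$-invariant and brings a marked point of the nearby smooth curves ever closer to $x$. The first step and (\ref{eqI}) confine the resulting families to one scheme of finite type, so some smooth curve passes through $x$. The first step, now with $\delta=0$, then gives the sharp bound.

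The use of Frobenius while fixing the image of a point is Mori's idea \cite{Mo}; Li and Zhou \cite{LZ} applied it to minimal log discrepancies of cones. Our parameter spaces adapt Drinfeld's proof \cite{Dr} of the Grinberg--Kazhdan theorem \cite{GK} to families of singular curves. The passage from arcs to divisors follows \cite{DL,ELM,Zh}.

\section{Proof of the main results}

\begin{lemma}\label{lemI}
Each of {\rm(i)} and {\rm(ii)} implies the Izumi condition.
\end{lemma}

\begin{proof}
In case (i) we may assume that $X$ is affine and strongly $F$-regular. By \cite[Theorem 4.3 and \S6]{SS}, there is a strongly $F$-regular pair $(X,\Delta_0)$ with $K_X+\Delta_0$ $\mathbb Q$-Cartier, and $(X,\Delta_0+\epsilon\Div g)$ is strongly $F$-regular for small rational $\epsilon>0$. Strongly $F$-regular pairs are klt \cite[Theorem 3.3]{HW}. So (\ref{eqI}) holds with $c=1/\epsilon$.

In case (ii), let $Y\to X$ be a log resolution. The crepant pull-back of $\Delta_0$ has simple normal crossings support and coefficients at most $1-\epsilon$, for some $0<\epsilon\le1$. Reduced simple normal crossings pairs are log canonical, so $a(E;X,\Delta_0)\ge\epsilon\, a(E;Y,0)$. On a smooth variety the log canonical threshold is at least the inverse of the multiplicity \cite[\S3]{Zh}. Thus $\ord_Eg\le\mu\, a(E;Y,0)$, where $\mu\ge1$ bounds the multiplicities of $g$ at the points of $Y$ above $x$.
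\end{proof}

If $x$ is smooth, blowing it up gives a divisor of log discrepancy $n-\mult_x\Delta\le n-\mult_\Gamma\Delta$. So from now on $x$ is singular. We fix an integral curve $\Gamma\not\subset\Sing X$ through $x$.

Shrink $X$ so that $X=\Spec R$ and $K_X+\Delta$ is an $\bR$-linear combination of principal divisors. Choose a finite, generically \'etale morphism
$$\pi:X\to\bA^n=\Spec A,\qquad A=k[\xi_1,\dots,\xi_n],\qquad\pi(x)=0.$$
Let $\omega=d\xi_1\wedge\dots\wedge d\xi_n$ and take $K_X=\Div\omega$, which is effective. Write
$$K_X+\Delta=\sum_i\alpha_i\Div g_i,\qquad \alpha_i\in\bR,\quad 0\ne g_i\in R.$$
Let $z\in R$ generate $k(X)$ over $k(\bA^n)$, and let $F$ be its monic minimal polynomial, which has coefficients in $A$. Choose $0\neq h\in A$ such that
\begin{equation}\label{eqh}
hR\subset A[z],\qquad h\in F'(z)A[z],\qquad h\in g_iR\ \text{ for all }i,\qquad h|_\Gamma=0.
\end{equation}
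This is possible because each condition defines a nonzero ideal of $A$. The zero locus of $h$ in $X$ contains $\Sing X$ and the supports of $K_X$ and $\Delta$. When the Izumi condition is assumed, we make these choices for $\Delta$ and $\Delta_0$ simultaneously, so that everything below applies to both.

\begin{lemma}\label{lemN}
Let $O$ be an $A$-algebra in which the image $q$ of $h$ is a nonzerodivisor, and suppose that $O$ is $q$-adically complete. For every $A$-algebra homomorphism $\bar\psi:R\to O/q^4$ there is a unique $A$-algebra homomorphism $\psi:R\to O$ with $\psi\equiv\bar\psi\bmod q^2$.
\end{lemma}

\begin{proof}
Lift $\bar\psi(z)$ to $z_0\in O$ and put $f_1=F'(z_0)$. Then $F(z_0)\in q^4O$, and $f_1$ divides $q$ by (\ref{eqh}). Write $F(z_0)=f_1\theta$ and $\theta=f_1\theta'$, with $\theta\in q^3O$ and $\theta'\in q^2O$. Then
$$F(z_0+\theta T)=f_1\theta\,\bigl(1+T+\theta'T^2G(T)\bigr)$$
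for a polynomial $G$ over $O$. By Hensel's lemma, $F$ has a root $z_1\equiv z_0\bmod q^3$.

This root defines a homomorphism $\psi:R\subset A[z][1/h]\to O[1/q]$. For $g\in R$, write $hg=G_g(z)$ with $G_g$ a polynomial over $A$. Then
$$q\psi(g)=G_g(z_1)\equiv G_g(z_0)\equiv q\bar\psi(g)\mod q^3.$$
Hence $\psi(g)\in O$ and $\psi(g)\equiv\bar\psi(g)\bmod q^2$.

If $z_2\equiv z_0\bmod q^2$ is another root, then $0=F(z_2)-F(z_1)=(z_2-z_1)f_2$ with $f_2\equiv f_1\bmod q^2$. So $f_2$ is a unit times the nonzerodivisor $f_1$, and $z_2=z_1$.
\end{proof}

We now construct the parameter spaces. A \emph{family of curves} is a flat morphism $\cC\to B$ of affine $k$-schemes of finite type, whose fibers are geometrically reduced of pure dimension one. Let $V$ be a finite-dimensional vector space with a linear map to $\cO(\cC)$. We call $V$ \emph{$m$-ample} if it surjects onto the ring of every subscheme of length at most $m$ of a closed fiber. For example, polynomials of degree at most $m$ in a set of generators of $\cO(\cC)$ form such a space.

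Put $P=B\times V^n$. There is a universal morphism $\varphi:\cC_P\to\bA^n$. Let $q=\varphi^*h$, and let $Z\subset\cC_P$ be its zero scheme. Fix $d\ge1$. For a $P$-scheme $T$, consider the open subschemes $Q\subset Z_T$ that are finite locally free of degree $d$ over $T$. Such a $Q$ is also closed in $Z_T$. Along $Q$ the function $q$ is a nonzerodivisor on the fibers, so it defines a relative effective Cartier divisor there. These subschemes are parametrized by an open subscheme $P_d$ of the Hilbert scheme of $d$ points of $Z/P$. It is \'etale over $P$, since $Q$ extends uniquely over nilpotent thickenings of $T$.

For an affine scheme $T$ over $P_d$, let $O_T$ be the completion of $\cO(\cC_T)$ along $Q$. It is an $A$-algebra via $\varphi$ and satisfies the hypotheses of Lemma \ref{lemN}. The quotient $O_T/q^m$ is locally free of rank $md$ over $T$. Define a functor over $P_d$ by
$$M(T)=\Hom_{A\text{-alg}}(R,O_T).$$
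We view its elements also as morphisms $\psi:\Spec O_T\to X$.

\begin{lemma}\label{lemM}
The functor $M$ is a scheme of finite type, quasi-finite over $P$. The function
$$e(w):=\sum_i\alpha_i\dim_{k(w)}O_w/\psi(g_i)$$
is locally constant on $M$.
\end{lemma}

\begin{proof}
The functor $M'(T)=\Hom_{A\text{-alg}}(R,O_T/q^4)$ is affine and of finite type over $P_d$. Lemma \ref{lemN} gives a natural map $\rho:M'\to M$, left inverse to the reduction map $M\to M'$. So $M$ is the closed subscheme of $M'$ on which the composite $M'\to M\to M'$ equals the identity.

Over a closed point of $P_d$, the ring $O_T$ is a finite product of complete local rings of a reduced curve. It contains only finitely many roots of $F$, and $\psi$ is determined by $\psi(z)$. This gives quasi-finiteness.

Finally, write $h=g_ig_i'$. The dimensions of $O_w/\psi(g_i)$ and $O_w/\psi(g_i')$ are upper semicontinuous in $w$, and their sum is $d$. So both are locally constant.
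\end{proof}

Let $M^\circ\subset M$ be the open subset where the fiber of $\cC$ is smooth along $Q$ and $\psi(Q)$ lies in the smooth locus $X_{\rm sm}$. At a closed point $w\in M^\circ$, the ring $O_w$ is a product of discrete valuation rings, and
$$e(w)=\deg\psi^*K_X+\deg\psi^*\Delta.$$

\begin{lemma}\label{lemD}
If $B$ is a smooth curve and $w\in M^\circ$ is a closed point, then
$$\dim_wM\ge\dim P-\deg\psi^*K_X.$$
\end{lemma}

\begin{proof}
The scheme of morphisms $\Spec(O_T/q^4)\to X_{\rm sm}$ is smooth over $P_d$ of relative dimension $4nd$. Near $w$, the scheme $M'$ is cut out in it by the $4nd$ equations $\pi\circ\bar\psi=\varphi$. Hence $\dim_wM'\ge\dim P$.

The fiber $\rho^{-1}(w)$ consists of the $\bar\psi$ congruent to $\psi$ modulo $q^2$. These form an affine space under
$$\Hom_{O_w}\bigl(\psi^*\Omega_{R/A},\,q^2O_w/q^4O_w\bigr).$$
Its dimension is at most the length of $\psi^*\Omega_{R/A}$. This module is the cokernel of the Jacobian matrix of $\pi$ along $\psi$, so its length is $\deg\psi^*K_X$. The lemma follows from $\dim_wM'\le\dim_wM+\dim\rho^{-1}(w)$.
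\end{proof}

A \emph{marked family} consists of:
\begin{itemize}
\item a smooth connected affine curve $B$ with a closed point $b$;
\item a family of curves $\cC\to B$, smooth over $B\setminus\{b\}$, with a section $\sigma$;
\item a nonconstant morphism $y:B\to\Gamma$ with $y(b)=x$.
\end{itemize}
Put $o=\sigma(b)$. Let $\beta:\Spec k[[u]]\to B$ be a nonconstant arc centered at $b$, and let $\widehat O$ be the complete local ring of $\cC\times_B\Spec k[[u]]$ at $o$. A \emph{solution} of the marked family is such a $\beta$ together with a $k$-morphism $\psi:\Spec\widehat O\to X$ satisfying
$$
\psi\circ\sigma=y\circ\beta,\qquad \psi^{-1}(\Sing X)\subset\{u=0\},\qquad \dim_k\widehat O/(u,\psi^*h)<\infty.
$$
The last number is the \emph{degree} of the solution. It is positive because $h(x)=0$.

Let $M_y\subset M$ be the closed subset where $\sigma\in Q$ and $\psi(\sigma)=y$. An arc $\Spec k[[u]]\to M_y$ is \emph{good} if its closed point lies over $b$, and its generic point lies in $M^\circ$ but not over $b$.

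\begin{lemma}\label{lemT}
{\rm(a)} If $V$ is $4d$-ample, a solution of degree $d$ gives rise to a good arc.

{\rm(b)} A good arc with closed point $w$ gives rise to a solution whose degree is the length of $Q_w$ at $o$.
\end{lemma}

\begin{proof}
(a) Put $q=\psi^*h$. The curve $\cC_b$ is reduced, so $u,q$ is a regular sequence in $\widehat O$. Hence $q$ is a nonzerodivisor, and $\widehat O/q^m$ is free of rank $md$ over $k[[u]]$. By Nakayama's lemma, $V\otimes k[[u]]\to\widehat O/q^4$ is surjective. Choose $\varphi\in V^n\otimes k[[u]]$ congruent to $\pi\circ\psi$ modulo $q^4$.

Then $\varphi^*h$ is a unit times $q$. Since $k[[u]]$ is complete, $Q=\Spec\widehat O/q$ is open and closed in the zero scheme of $\varphi^*h$, and the completion along $Q$ is $\widehat O$. Lemma \ref{lemN} gives a lift $\psi'$ of $\varphi$ with $\psi'\equiv\psi\bmod q^2$. This is an arc in $M$. The section $\sigma$ lies in $Q$ because $h|_\Gamma=0$, and $\psi'|_Q=\psi|_Q$. So the arc is good.

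(b) For $T=\Spec k[[u]]$, the ring $O_T$ is the product of the complete local rings of $\cC_T$ at the points of $Q_w$. Restrict $\psi$ to the factor at $o$. The preimage of $\Sing X$ is contained in $Q$, and it misses the generic fiber of $Q$ by the definition of $M^\circ$.
\end{proof}

The next result does not use the Izumi condition.

\begin{theorem}\label{key}
Suppose that a marked family has a solution, and let $d$ be the least degree of a solution. Let $r$ be the number of branches of $(\cC_b,o)$ and $\delta$ its $\delta$-invariant. Then there are prime divisors $E_1,\dots,E_r$ over $X$ with center $x$, not necessarily distinct, and positive integers $j_1,\dots,j_r$ such that
$$
\sum_{i=1}^rj_i\ord_{E_i}h=d
\qquad\text{and}\qquad
\sum_{i=1}^rj_i\,a(E_i;X,\Delta)\le n(\delta+1)-\mult_\Gamma\Delta.
$$
\end{theorem}

\begin{proof}
Put $m=\mult_\Gamma\Delta$. The complete local ring of $\cC_b$ at $o$ has codimension $\delta$ in its normalization $k[[t]]^r$. Choose $\ell\ge4d$ such that it contains $t^\ell k[[t]]^r$. Form $M$ with this $d$ and an $r\ell$-ample space $V$.

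By Lemma \ref{lemT}(a) there is a good arc. Let $W_0\subset M_y$ be the closure of its image, and let $e$ be the value on $W_0$ of the function in Lemma \ref{lemM}. A general closed point $w\in W_0$ lies in $M^\circ$, and every irreducible component of $M$ through $w$ contains $W_0$. At $w$ we have $\deg\psi^*\Delta\ge m$, since $\psi(\sigma)\in\Gamma\cap X_{\rm sm}$. By Lemma \ref{lemD}, some irreducible component $W\supset W_0$ of $M$ satisfies
$$\dim W\ge1+n\dim V-e+m.$$

The condition $\varphi(\sigma)=\pi(y)$ consists of $n$ equations. Let $W_1\supset W_0$ be an irreducible component of their zero locus in $W$, so that $\dim W_1\ge\dim W-n$. We claim that $W_1\subset M_y$. Over $W_1$ the section $\sigma$ lies in $Z$. Since $Q$ is open and closed in $Z$ and contains $\sigma$ over $W_0$, it contains $\sigma$ over $W_1$. Thus $\psi(\sigma)$ defines a morphism from $W_1$ to $B\times_{\bA^n}X$, a scheme finite over $B$. The closure of its image is irreducible and contains the graph of $y$. So it equals this graph, which proves the claim.

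The variety $W_1$ dominates $B$, meets $M^\circ$, and has a nonempty fiber over $b$. Let $W_2$ be an irreducible component of this fiber. Then
\begin{equation}\label{eqlow}
\dim W_2\ge n\dim V-e+m-n.
\end{equation}
Every closed point $w\in W_2$ is the closed point of a good arc in $W_1$. By Lemma \ref{lemT}(b) and the minimality of $d$, the scheme $Q_w$ is supported at $o$. The same therefore holds at the generic point of $W_2$.

Let $\kappa$ be the function field of $W_2$. Restricting $\psi$ to the normalized branches of $(\cC_b,o)$ gives arcs $\gamma_1,\dots,\gamma_r:\Spec\kappa[[t]]\to X$ centered at $x$. A nonzerodivisor has the same colength on a reduced curve germ as on its normalization. Hence
$$\sum_i\ord_{\gamma_i}h=d,\qquad\sum_i\ord_{\gamma_i}(K_X+\Delta)=e.$$
Let $J_\ell=(k[t]/t^\ell)^n$, viewed as an affine space. Let $c_i$ be the codimension in $J_\ell$ of the closure of the point $\pi\circ\gamma_i\bmod t^\ell$. The linear map $V^n\to J_\ell^r$ has rank $n(r\ell-\delta)$, and $W_2\to V^n$ is quasi-finite. Therefore
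\begin{equation}\label{equp}
\dim W_2\le n\dim V-n(r\ell-\delta)+\sum_i(n\ell-c_i)=n\dim V+n\delta-\sum_ic_i.
\end{equation}
Comparing (\ref{eqlow}) with (\ref{equp}) gives
$$\sum_i\bigl(c_i-\ord_{\gamma_i}(K_X+\Delta)\bigr)\le n(\delta+1)-m.$$
Now apply Lemma \ref{lemA} of the Appendix to each $\gamma_i$.
\end{proof}

It remains to find marked families with solutions and small $\delta$. We start with no control on $\delta$.

\begin{lemma}\label{lemS}
There are a marked family and a morphism $f:\cC\to X$ such that $f\circ\sigma=y$, $f^{-1}(\Sing X)=\{o\}$, and $f^*h$ vanishes identically on no component of $\cC_b$.
\end{lemma}

\begin{proof}
Cut $X$ by $n-2$ general linear combinations of generators of the ideal of $\Gamma$. Away from $\Gamma$, they cut $X$, $\Sing X$ and $\{h=0\}$ properly. Since $X$ is normal, we obtain an integral surface which contains $\Gamma$, is not contained in $\{h=0\}$, and meets $\Sing X$ in a finite set. Let $S$ be its normalization. Choose a curve $\Gamma'\subset S$ above $\Gamma$ and a point $o\in\Gamma'$ above $x$. Shrink $S$ so that $S\setminus\{o\}$ is smooth and maps to $X_{\rm sm}$.

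Let $U$ be a finite-dimensional space of functions vanishing at $o$ that surjects onto $\cO_S/\mathfrak m_{o'}^2$ for all closed points $o'\ne o$. The vanishing of $ds$ at $o'$ imposes two linear conditions on $s\in U$. So a general $s\in U$ has finitely many critical points. It also vanishes identically on no curve contained in $\{h=0\}$, and in particular not on $\Gamma'$. After shrinking $S$, the flat morphism $s:S\to\bA^1$ is smooth outside $o$. Its zero fiber is a generically reduced Cartier divisor on a normal surface, hence reduced.

Let $B$ be the normalization of $\Gamma'$ and $b$ a point above $o$. Shrink $B$ so that $b$ is the only zero of $s$ on $B$. Take $\cC=S\times_{\bA^1}B$, with its natural section and its natural map to $X$.
\end{proof}

\begin{proposition}\label{smooth}
If the Izumi condition holds at $x$, then some marked family with $\cC\to B$ smooth has a solution.
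\end{proposition}

\begin{proof}
Start with the family of Lemma \ref{lemS}, and let $\delta$ be the $\delta$-invariant of $(\cC_b,o)$. After shrinking $B$, there is $\lambda\in\cO(B)$ with divisor $b$.

We first put all Frobenius twists of this family into a single one. The data $(\cC\to B,\sigma,\lambda)$ descend to a finitely generated $\bF_p$-subalgebra $\Lambda\subset k$. Enlarging $\Lambda$, we may assume that the model $\cC_\Lambda\to B_\Lambda$ is flat, has geometrically reduced fibers of pure dimension one, and is smooth where $\lambda\ne0$. Then
$$\mathfrak C:=\cC_\Lambda\otimes_{\bF_p}k\longrightarrow\mathfrak B:=B_\Lambda\otimes_{\bF_p}k$$
is a family of curves with a section $\sigma$, smooth where $\lambda\ne0$.

For $\nu\ge0$, the homomorphism $\Lambda\to k$, $a\mapsto a^{1/p^\nu}$, defines a closed point of $\Spec(\Lambda\otimes_{\bF_p}k)$. Let $\cC_\nu\to B_\nu$ be the fiber of $\mathfrak C\to\mathfrak B$ over it. This is the base change of $\cC\to B$ by an automorphism of $k$. In particular, its fiber over $\lambda=0$ has the same $\delta$-invariant at the marked point. The formula $g\otimes a\mapsto g^{p^\nu}\otimes a$ defines $k$-morphisms
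$$\Phi_\nu:\cC_\nu\to\cC,\qquad\Phi_\nu:B_\nu\to B.$$
They are homeomorphisms, and they commute with the projections and the sections. With $y_\nu=y\circ\Phi_\nu$ we obtain a marked family, for which the completion of $f\circ\Phi_\nu$ is a solution. Moreover,
\begin{equation}\label{eqF}
y_\nu^*\xi_i\in\lambda^{p^\nu}\cO(B_\nu)\qquad\text{for }i=1,\dots,n.
\end{equation}

Let $d_\nu$ be the least degree of a solution of this marked family. Apply Theorem \ref{key} to $\Delta_0$, and (\ref{eqI}) to $g=h$. We get
$$d_\nu\le c\,n(\delta+1),$$
with $c$ independent of $\nu$. So $d_\nu$ takes some value $d$ infinitely often.

Form $M$ for the family $\mathfrak C\to\mathfrak B$, this $d$, and a $4d$-ample space $V$. The construction of $M$ commutes with base change. So Lemma \ref{lemT}(a) gives arcs $\tau_\nu$ in $M$, good over $B_\nu$, for infinitely many $\nu$. All of them lie in the closed subset where $\sigma\in Q$ and $\psi(\sigma)\in\Gamma$. Let $W$ be an irreducible component of this subset containing infinitely many $\tau_\nu$, with its reduced structure, and put
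$$\ev=\psi(\sigma):W\to\Gamma.$$

We claim that there is a closed point $w\in W$ with $\ev(w)=x$ and $\lambda(w)\ne0$. Suppose not. Let $W'\subset W$ be the complement of the preimage of the finite set $\pi^{-1}(0)\setminus\{x\}$. It is open and contains each $\tau_\nu$ that lies in $W$. On $W'$, the function $\lambda$ vanishes wherever all the $\ev^*\xi_i$ vanish. Since $W'$ is of finite type, some power $\lambda^N$ is a section of the ideal sheaf generated by the $\ev^*\xi_i$. The order of $\lambda$ along $\tau_\nu$ is finite and positive, so (\ref{eqF}) gives $N\ge p^\nu$ for infinitely many $\nu$. This is absurd, and the claim follows.

The variety $W$ meets $M^\circ$. Choose a smooth connected affine curve $B'$ and a morphism $B'\to W\cap\{\lambda\ne0\}$ which sends a point $b'$ to $w$ and the generic point into $M^\circ$. The pull-back of $\mathfrak C$ is smooth over $B'$. The map $y'=\ev|_{B'}$ is nonconstant, since its value at $b'$ is the singular point $x$ and its general value lies in $X_{\rm sm}$. This is a marked family, and the completion of $B'$ at $b'$ is a good arc for it. Lemma \ref{lemT}(b) provides the solution.
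\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{key} to the marked family of Proposition \ref{smooth}, for which $r=1$ and $\delta=0$. We obtain a divisor $E$ with center $x$ and an integer $j\ge1$ such that
$$j\,a(E;X,\Delta)\le n-\mult_\Gamma\Delta.$$
If $a(E;X,\Delta)\ge0$, this proves the inequality. Otherwise $\mld_x(X,\Delta)=-\infty$, as one sees by successive blow-ups of codimension two centers in the strict transforms of $E$. For the last two assertions, take $\Gamma$ inside a component of $\Delta$ through $x$. This is possible because no divisor is contained in $\Sing X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Take the solution from Proposition \ref{smooth}. By smoothness, $\widehat O\simeq k[[u,t]]$ with $\sigma=\{t=0\}$. The preimage of $\Sing X$ lies in $\{u=\psi^*h=0\}$, which is the closed point. The axis $\{t=0\}$ dominates $\Gamma$ because $y\circ\beta$ is nonconstant.
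\end{proof}

\begin{proof}[Proof of Proposition \ref{cone}]
We may assume that $x$ is singular and $\mld_x(X,\Delta)\ge0$. Let $\Gamma$ be the closure of a $\mathbb G_m$-orbit in $X_{\rm sm}$, and choose $\pi$ and $h$ on a neighborhood of $x$ as above. Cut $X$ by $n-2$ general homogeneous elements of sufficiently divisible degree in the ideal of $\Gamma$. As in Lemma \ref{lemS}, we obtain an invariant surface which contains $\Gamma$, is not contained in $\{h=0\}$, and meets $\Sing X$ only at $x$.

By \cite{De}, its normalization is the spectrum of the section ring of an ample $\mathbb Q$-divisor on a smooth projective curve. This divisor becomes integral on a finite cover $C$ of the curve. Let $g$ be the genus of $C$, and compose further with relative Frobenius maps, which preserve the genus. We find, for arbitrarily large $N$, a smooth projective curve $C'$ of genus $g$ and a line bundle $L$ of degree $N$ on it, such that the cone
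$$S=\Spec\bigoplus_{i\ge0}H^0(C',L^i)$$
maps finitely onto our surface, compatibly with the gradings.

Assume $N>2g$ and let $s\in H^0(C',L)$ be general. Its divisor $D$ is reduced, so $s:S\to\bA^1$ is smooth outside the vertex. The zero fiber has coordinate ring
$$\bigoplus_{i\ge0}H^0(L^i)/sH^0(L^{i-1})\ \subset\ \bigoplus_{i\ge0}H^0(L^i|_D)\simeq k[t]^N.$$
The cokernel of this inclusion has dimension $N-1$ in degree $0$, at most $g$ in degree $1$, and $0$ in higher degrees. So the zero fiber is reduced, with $r=N$ branches and $\delta\le N-1+g$. Since $s$ is general, none of these branches lies in $\{h=0\}$.

A ray of $S$ above $\Gamma$ gives a section of $s$. Over a neighborhood of $0\in\bA^1$ we thus have a marked family, and the map $S\to X$ gives a solution. By Theorem \ref{key},
$$N\cdot\mld_x(X,\Delta)\le n(N+g).$$
Let $N$ tend to infinity.
\end{proof}

\section{Appendix}

We prove here the comparison between codimension and log discrepancy used in Theorem \ref{key}. It is a variant, in the coordinates given by $\pi$, of the relation between cylinders of arcs and divisorial valuations in \cite{ELM}; see \cite{Zh,IR} for positive characteristic. It needs no resolution of singularities. We keep the notation of (\ref{eqh}), and for an arc $\gamma$ we write $\ord_\gamma(K_X+\Delta)=\sum_i\alpha_i\ord_\gamma g_i$.

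\begin{lemma}\label{lemA}
Let $\kappa\supset k$ be a field, and let $\gamma:\Spec\kappa[[t]]\to X$ be an arc centered at $x$ with $d=\ord_\gamma h<\infty$. Let $\ell\ge4d$, and let $c$ be the codimension in $J_\ell$ of the closure of the point $\pi\circ\gamma\bmod t^\ell$. Then there are a prime divisor $E$ over $X$ with center $x$ and an integer $j\ge1$ such that
$$j\ord_Eh=d\qquad\text{and}\qquad j\,a(E;X,\Delta)\le c-\ord_\gamma(K_X+\Delta).$$
\end{lemma}

\begin{proof}
Put $\varphi=\pi\circ\gamma+\sum_{i\ge\ell}a_it^i$, where the entries of the vectors $a_i$ are independent variables over $\kappa$. The arc $\varphi$ dominates $\bA^n$. For every $\ell'\ge\ell$, the closure of its truncation has codimension $c$ in $J_{\ell'}$. By Lemma \ref{lemN}, $\varphi$ lifts to an arc $\gamma'$ on $X$ congruent to $\gamma$ modulo $t^{2d}$. So $v=\ord_{\gamma'}$ is a valuation of $k(X)$ with center $x$, and it agrees with $\ord_\gamma$ on $h$ and on the $g_i$.

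Let $\mu:Y\to\bA^n$ be a generically \'etale morphism from a smooth variety. Suppose that $\varphi$ lifts to an arc on $Y$ along which the Jacobian of $\mu$ has order $\epsilon$. Suppose also that this arc has order at least $j\ge0$ along a smooth divisor; for $j=0$ this is no condition. We claim that
\begin{equation}\label{eqJ}
c\ge j+\epsilon.
\end{equation}
This is the easy half of the change of variables lemma of \cite{DL}. Take $\ell'>\ell+2\epsilon+j$. The jets modulo $t^{\ell'}$ on $Y$ that satisfy the two order conditions form a locally closed set $N$ of dimension at most $n\ell'-j$. Given a $k$-point of $N$, consider the jets that are congruent to it modulo $t^{\ell'-\epsilon}$ and have the same image in $J_{\ell'}$. They all lie in $N$. They form an affine space under the kernel of the Jacobian matrix acting on $(k[t]/t^\epsilon)^n$, and this kernel has dimension $\epsilon$ by the Smith normal form. So the image of $N$ in $J_{\ell'}$ has dimension at most $n\ell'-j-\epsilon$. It contains the truncation of $\varphi$, which proves (\ref{eqJ}).

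Start with $Y=\bA^n$. As long as the center of $v$ on $Y$ has codimension at least two, shrink $Y$ so that the center is smooth, and blow it up. The arc $\varphi$ lifts at each step, and $\epsilon$ increases strictly. By (\ref{eqJ}) the process stops. Thus $v$ is divisorial on $k(\bA^n)$, and hence on the finite extension $k(X)$. Write $v=j\ord_E$.

Now choose a smooth variety $Y$ with a birational morphism to $X$, not necessarily proper, on which $E$ is a smooth divisor and $\Div\omega$ is a multiple of $E$. The arc $\gamma'$ lifts to $Y$, and (\ref{eqJ}) gives $c\ge j(1+\ord_E\omega)$. Since
$$a(E;X,\Delta)=1+\ord_E\omega-\sum_i\alpha_i\ord_Eg_i,$$
the lemma follows.
\end{proof}

\end{document}
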